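\documentclass[12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[parfill]{parskip}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\let\div\relax
\DeclareMathOperator{\div}{div}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Scal}{Scal}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\supp}{supp}
\newcommand{\M}{\mathcal M}
\newcommand{\Ham}{\mathcal H}
\newcommand{\og}{{\overline g}}
\newcommand{\ob}{{\overline b}}
\newcommand{\tg}{{\widetilde g}}
\newcommand{\onabla}{\overline\nabla}
\newcommand{\m}{\mathfrak m}
\newcommand{\w}{\mathbf w}

\title{A coupled Jang system and the positive mass theorem for asymptotically anti-de Sitter initial data in all dimensions}
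\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove the positive mass theorem for asymptotically anti-de Sitter initial data sets in every dimension $n\ge3$, with no spin, maximality or solvability assumption. The mass vector is future timelike unless the data is a slice of anti-de Sitter spacetime, and the energy dominates the linear momentum and the angular momentum in each plane. The non-strict inequalities persist in the presence of trapped boundaries and arbitrary other ends. The proof rests on a global existence theorem for a regularized equation of Jang type coupled to an equation for the lapse.
\end{abstract}

\section{Introduction}

An initial data set $(M,g,K)$ consists of a Riemannian $n$-manifold and a symmetric $2$-tensor, regarded as the two fundamental forms of a spacelike hypersurface. Its mass measures the deviation from a model at infinity. When the cosmological constant vanishes, the models are the Euclidean slice $(\mathbb R^n,\delta,0)$ and the hyperboloid $(\mathbb H^n,b,b)$ in Minkowski spacetime. When it is negative, the model is the totally geodesic slice $(\mathbb H^n,b,0)$ of anti-de Sitter spacetime. In each case the dominant energy condition is expected to force positive mass, except for slices of the model spacetime.

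For Euclidean asymptotics this goes back to Schoen and Yau \cite{SY1,SY2} and, on spin manifolds, to Witten \cite{Witten}. The reduction to a Riemannian statement by the Jang equation was extended to $n\le7$ by Eichmair \cite{Eichmair}, and to hyperboloidal data by Sakovich \cite{Sakovich} and Lundberg \cite{Lundberg}. After Brendle and Wang \cite{BW1} proved the Riemannian theorem in all dimensions, the dimension restriction was removed from the spacetime results by Brendle and Wang \cite{BW2}, by Hirsch, Khuri, Lesourd and Zhang \cite{HKLZ}, and by Tsang \cite{Tsang}. For asymptotically hyperbolic manifolds we refer to Wang \cite{Wang}, Chru\'sciel and Herzlich \cite{CH}, Chru\'sciel and Delay \cite{CD}, and Huang, Jang and Martin \cite{HJM}.

Less is known for anti-de Sitter asymptotics with general $K$. On spin manifolds, positivity was proved by Maerten \cite{Maerten} and by Chru\'sciel, Maerten and Tod \cite{CMT}, and the equality cases were analysed by Hirsch and Zhang \cite{HZ}. The non-spin case is recorded as open in \cite{HKLZ}. Cha and Khuri \cite{CK} proposed an approach through the generalized Jang equation of Bray and Khuri \cite{BK}, which involves a graph function $f$ and a warping factor $u$. Meco \cite[Theorem 5.1]{Meco} constructed geometric solutions of this equation for prescribed $u$ and $3\le n\le7$. He deduced that the mass vector is future causal, with rigidity at zero energy, \emph{provided} that a coupled system for $(f,u)$ has an entire solution \cite[Theorem 6.2]{Meco}. As he notes, such a solution is not expected to exist for all data. In dimension three, a recent manuscript of OpenAI \cite{OpenAI} obtains the anti-de Sitter Penrose inequality by solving a different coupled system with degree theory. It is the closest work in method that we know of, and it concerns orientable three-manifolds, which are spin.

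In this article we prove the conclusion of \cite[Theorem 6.2]{Meco} without the solvability hypothesis, in all dimensions and in a stronger form. We consider smooth data with the same decay as in \cite{Meco}. Let $E$, $\mathbf C$, $\mathbf P$ and $\mathbf L$ be the energy, centre of mass, linear momentum and angular momentum, so that $(E,\mathbf C)$ is the mass vector of \cite{Meco}. Our main result, Theorem \ref{thm:main}, states that the dominant energy condition implies
\begin{equation}\label{eq:main}
E+\mathbf L(p,q)\ \ge\ |\mathbf C\cdot p+\mathbf P\cdot q|
\quad\text{for all }p,q\in\mathbb R^n\text{ with }|p|,|q|\le1,\ p\cdot q=0,
\end{equation}
and that $E>|\mathbf C|$ unless $(M,g,K)$ is a slice of anti-de Sitter spacetime. Taken in all charts at infinity, \eqref{eq:main} says that every static observer of anti-de Sitter spacetime measures nonnegative energy. Theorem \ref{thm:ends} extends \eqref{eq:main} to data with weakly trapped boundary and arbitrary further ends. One part of the spinorial theory is not recovered. For $n\ge4$, spinors bound the \emph{sum} of the angular momenta in mutually orthogonal planes by $E$, whereas \eqref{eq:main} bounds them one at a time. We do not know whether the stronger bound holds on non-spin manifolds.

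The proof uses a new coupled system. We take as unknown the lapse $N=u\sqrt{1+u^2|df|^2}$ instead of $u$, and we trace the Jang tensor with $g$ instead of the metric of the graph. With $X=u^2\nabla f$, the system is
\begin{equation}\label{eq:system0}
\div X=N\tr K,\qquad \Delta N-\div(KX)=nN .
\end{equation}
The first equation resembles the spacetime harmonic equation of \cite{HKK}. Since $|X|<N$, the second bounds $N$ from both sides however steep the graph is, and the two together give a gradient estimate for $f$. We add the capillarity term of \cite{SY2} to the first equation. As in \cite{BW2}, this term is cut off and kept in the argument, so that no singular hypersurfaces occur. A conformal change, in the spirit of \cite[Section 6]{Meco}, then produces \emph{hyperboloidal} data whose umbilic second fundamental form absorbs the capillarity error. To these data we apply the positive mass theorem of \cite{HKLZ}, which relies on \cite{BW1}; both are recent preprints.

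Section \ref{sec:prelim} fixes notation and states the results we quote. The lapse equation is treated in Section \ref{sec:lapse} and the regularized system is solved in Section \ref{sec:system}. Section \ref{sec:formula} contains a formula for the mass, from which the main theorem is derived in Section \ref{sec:pmt}. Boundaries and other ends are the subject of Section \ref{sec:ends}.

\section{Preliminaries}\label{sec:prelim}

Throughout, $n\ge3$, $M$ is connected, and $g$ and $K$ are smooth. Unlabelled operators, norms and integrals refer to $g$, which we also use to raise and lower indices. We realize $\mathbb H^n$ as $\mathbb R^n$ with
\[
b=\sum_{i=1}^n dV_i^2-dV_0^2,\qquad V_i=x^i,\qquad V_0=\sqrt{1+|x|^2},\qquad \rho=V_0^{-1}.
\]
The functions $V$ in $\mathcal N=\operatorname{span}\{V_0,\dots,V_n\}$ satisfy $\Hess^bV=Vb$. We write $B_r(x)$, $r\le2$, for balls in uniformly controlled coordinate charts centred at $x$. The space $C^{k,\alpha}_\delta$ has the norm $\sup_x\rho(x)^{-\delta}\|\cdot\|_{C^{k,\alpha}(B_1(x))}$. Note that $\rho^\delta$ is integrable when $\delta>n-1$.

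\begin{definition}\label{def:ads}
A manifold $(M,g)$ without boundary is \emph{asymptotically hyperbolic} if the complement of a compact set is identified with the exterior of a ball in $\mathbb H^n$ in such a way that $g-b\in C^{2,\alpha}_\tau$, where $0<\alpha<1$ and $\tau>n/2$. Put
\[
2\mu=\Scal^g+n(n-1)+(\tr K)^2-|K|^2,\qquad J=\div K-d\tr K .
\]
We call $(M,g,K)$ \emph{asymptotically anti-de Sitter} if, in addition, $K\in C^{1,\alpha}_\tau$ and $\rho^{-1}(|\mu|+|J|)\in L^1$. The \emph{dominant energy condition} is $\mu\ge|J|$.
\end{definition}

Under the dominant energy condition, the integrability assumption is equivalent to the condition $\rho^{-1}(\Scal^g+n(n-1))\in L^1$ of \cite{Meco}. Decreasing $\tau$, we always assume $n/2<\tau<n-1$. At infinity
\begin{equation}\label{eq:rho}
(\Delta-n)\rho^\delta=\big((\delta+1)(\delta-n)+o(1)\big)\rho^\delta,
\end{equation}
and $\Delta-n:C^{2,\alpha}_\delta\to C^{0,\alpha}_\delta$ is an isomorphism for $-1<\delta<n$; see \cite[Section 2]{HJM}.

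\begin{definition}
For $V\in\mathcal N$ and a symmetric tensor $e$ let
\[
\mathbb U_b(V,e)=V(\div_be-d\tr_be)+(\tr_be)\,dV-e(\nabla^bV,\cdot).
\]
If $Y$ is a Killing field of $b$, the \emph{charge} of $(V,Y)$ is
\[
\Ham(V,Y)=\lim_{r\to\infty}\int_{\{|x|=r\}}\big[\mathbb U_b(V,g-b)-2\big(K-(\tr_bK)b\big)(Y,\cdot)\big](\nu)\,d\mu^b .
\]
The \emph{mass functional} is $\M_g(V)=\Ham(V,0)$. With $Y_{ij}=V_i\nabla^bV_j-V_j\nabla^bV_i$ we set
\[
E=\M_g(V_0),\quad \mathbf C_i=\M_g(V_i),\quad \mathbf P_i=\Ham(0,Y_{0i}),\quad \mathbf L_{ij}=\Ham(0,Y_{ij})\qquad(1\le i,j\le n).
\]
\end{definition}

We have dropped the usual positive normalizing factor. Because of the identity
\begin{equation}\label{eq:U}
\div_b\mathbb U_b(V,e)=V\,D\Scal_b(e),
\end{equation}
the flux density has integrable divergence. Hence the limit exists, does not depend on the exhaustion, and is equivariant under isometries of $b$; see \cite{CH,CN,Michel}. We shall use the following two results.

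\begin{theorem}\label{thm:quoted}
Let $(M,g)$ be asymptotically hyperbolic.
\begin{enumerate}
\item[(i)] \cite[Theorem 1.1]{HKLZ} Suppose that $g-b\in C^{6,\alpha}_\tau$, and that $k$ is a smooth symmetric tensor with $\Scal^g+(\tr k)^2-|k|^2\ge2|\div k-d\tr k|$. Suppose also that $k=g$ and $\Scal^g=-n(n-1)$ outside a compact set. Then $E\ge|\mathbf C|$.
\item[(ii)] \cite[Theorem 2]{HJM} Suppose that $\Scal^g\equiv-n(n-1)$, that $E=|\mathbf C|$, and that $E\ge|\mathbf C|$ for all nearby asymptotically hyperbolic metrics with this scalar curvature. Then $(M,g)$ is isometric to $\mathbb H^n$.
\end{enumerate}
\end{theorem}

It is convenient to restate them as follows.

\begin{proposition}\label{prop:comparison}
Let $(M,\tg)$ be asymptotically hyperbolic, let $y\in C^\infty_c(M,\mathbb R^2)$, and suppose that
\begin{equation}\label{eq:target}
\Scal^{\tg}=-n(n-1)(1+|y|^2)+D_{\tg},\qquad D_{\tg}:=\frac{4|dy|_{\tg}^2}{1+2|y|^2}.
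\end{equation}
Then $\M_{\tg}(V_0+p\cdot x)\ge0$ for $|p|\le1$. If $y=0$ and equality holds for some such $p$, then $(M,\tg)$ is isometric to $\mathbb H^n$.
\end{proposition}

\begin{proof}
For $k=(1+2|y|^2)^{1/2}\tg$ we have, with respect to $\tg$,
\[
\Scal+(\tr k)^2-|k|^2=n(n-1)|y|^2+D_{\tg}\ge2(n-1)|y|D_{\tg}^{1/2}\ge2|\div k-d\tr k| .
\]
So Theorem \ref{thm:quoted}(i) applies if $\tg-b\in C^{6,\alpha}_{\tau'}$ for some $\tau'>n/2$.

In general we approximate. A metric $\psi^{4/(n-2)}g'$ satisfies \eqref{eq:target} exactly when
\begin{equation}\label{eq:yamabe}
\tfrac{4(n-1)}{n-2}\Delta^{g'}\psi=(\Scal^{g'}-D_{g'})\psi+n(n-1)(1+|y|^2)\psi^{\frac{n+2}{n-2}} .
\end{equation}
Fix $\tau'\in(n/2,\tau)$. At $g'=\tg$, $\psi=1$ the linearization in $\psi$ is a multiple of $\Delta^{\tg}-n(1+|y|^2)$, an isomorphism $C^{2,\alpha}_{\tau'}\to C^{0,\alpha}_{\tau'}$. Cutting off $\tg-b$ gives metrics $g_j$ which equal $b$ near infinity and converge to $\tg$ in $C^{2,\alpha}_{\tau'}$. The implicit function theorem gives solutions $\psi_j\to1$ of \eqref{eq:yamabe} for $g'=g_j$, and $\psi_j-1\in C^{6,\alpha}_{\tau'}$ by Schauder estimates. The metrics $\psi_j^{4/(n-2)}g_j$ have scalar curvature $-n(n-1)$ outside $\supp y$. By \eqref{eq:U}, their masses differ from the fluxes through $\{|x|=r\}$ by $O(r^{n-2\tau'})$, uniformly in $j$. Hence the masses converge to that of $\tg$, which proves the inequality. The last assertion now follows from Theorem \ref{thm:quoted}(ii).
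\end{proof}

We next introduce the unknowns. For a tangent vector $z$ let
\[
\gamma(z)=\frac{2}{1+\sqrt{1+4|z|^2}},\qquad \w(z)=\gamma(z)z .
\]
Then $\gamma=1-|\w|^2$ and $\langle\w(z),z\rangle\ge|z|-\frac12$. The derivative $D\w(z)$ is symmetric, with eigenvalue $\gamma^2/(1+|\w|^2)$ in the direction of $z$ and eigenvalue $\gamma$ on $z^\perp$. Given functions $N>0$ and $f$, we put $z=N\nabla f$ and
\[
w=\w(z),\quad X=Nw,\quad u=N\sqrt{\gamma(z)},\quad v=\log u,\quad W=N/u,\quad \og=g+u^2df^2 .
\]
It follows that
\[
X=u^2\nabla f,\qquad N^2=u^2+|X|^2,\qquad dV^{\og}=W\,dV^g,\qquad \nabla_wf=N|df|_{\og}^2 .
\]
The $\og$-gradient of a function is $\onabla\psi=\nabla\psi-(\nabla_w\psi)w$. We also set
\[
A=\frac{1}{2N}\mathcal L_Xg=\frac{u\Hess f+du\otimes df+df\otimes du}{W},\qquad Q=A-K,\qquad h=\tr Q .
\]
In this notation the generalized Jang equation is $\tr_{\og}Q=0$, whereas the first equation of \eqref{eq:system0} is $h=0$. Differentiating $X=u^2\nabla f$ and $N^2=u^2+|X|^2$ gives
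\begin{equation}\label{eq:first}
\nabla_iX_j=NA_{ij}+v_iX_j-v_jX_i,\qquad \nabla N=AX+N\onabla v .
\end{equation}
Geometrically, the graph $\{t=f\}$ in the static spacetime
\begin{equation}\label{eq:static}
(\mathbb R\times M,\,-u^2dt^2+\og)
\end{equation}
has induced metric $g$. Along it $\partial_t=N\mathbf n-X$, where $\mathbf n$ is the future unit normal. As $\partial_t$ is a Killing field, the second fundamental form of the graph is $A$.

\begin{definition}
A \emph{background} is a pair $(V,f_0)$ on $\mathbb H^n$ of one of the following types.
\begin{enumerate}
\item[I.] $V=V_0$ and $f_0=\beta\arctan(\beta\theta V_1/V_0)$, where $|\theta|<1$ and $\beta=(1-\theta^2)^{-1/2}$. We then set $p=0$.
\item[II.] $V=V_0+p\cdot x$ and $f_0=0$, where $|p|\le1$. We then set $\theta=0$.
\end{enumerate}
We denote by $Y$, $u_0$, $\ob$ the values of $X$, $u$, $\og$ for $(g,N,f)=(b,V,f_0)$.
\end{definition}

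For type II we have $Y=0$, $u_0=V$ and $\ob=b$. For type I, the relation $|Y_{01}|_b^2=V_0^2-V_1^2$ gives $Y=\theta Y_{01}$ and $\beta^2u_0^2=V_0^2+\beta^2\theta^2V_1^2$. Thus $(\beta u_0,f_0/\beta)$ are the polar coordinates of $(V_0,\beta\theta V_1)$, and so
\begin{equation}\label{eq:Xi}
\ob=\Xi^*b,\qquad \beta u_0=V_0\circ\Xi,\qquad\text{where }\ \Xi(x)=(\beta x^1,x^2,\dots,x^n).
\end{equation}
In both cases $Y$ is a Killing field, so the background solves \eqref{eq:system0} on $(\mathbb H^n,b,0)$ with $Q=0$. The metrics $b$ and $\ob$ define the same weighted spaces. Moreover $\rho/2\le V\le2/\rho$ and $|dV|_b\le V$, and $V\,df_0$ is bounded with all derivatives.

Fix a closed exterior region $M_\infty=\{|x|\ge R_0\}$ inside the chart at infinity. With a fixed cut-off we interpolate $\rho$, $V$ and $f_0$ to the constants $1$, $1$ and $0$, so that they are defined on $M$ and constant near $\overline{M\setminus M_\infty}$. Unless stated otherwise, the constants $c,C>0$ depend on the data and on $\theta$, but not on $p$ or on the parameters $\epsilon,\zeta$ introduced below. They are also uniform when $(K,\theta)$ is replaced by $(tK,t\theta)$ with $0\le t\le1$. In Sections \ref{sec:lapse}--\ref{sec:formula} the data are asymptotically anti-de Sitter and no energy condition is assumed.

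\section{The equation for the lapse}\label{sec:lapse}

\begin{proposition}\label{prop:lapse}
Let $|p|<1$ and let $w\in C^{1,\alpha}_0$ be a vector field with $|w|\le1$. There is a unique $N\in V+C^{2,\alpha}_{\tau-1}$ such that
\[
\mathcal PN:=\Delta N-\div(NKw)-nN=0 .
\]
With constants independent of $w$ and of $x\in M$,
\begin{equation}\label{eq:Nbounds}
N\ge cV,\qquad |N-V|\le C\rho^\tau V,\qquad \|N/V\|_{W^{1,2n}(B_1(x))}\le C .
\end{equation}
The norm $\|N/V-1\|_{C^{2,\alpha}_\tau}$ is bounded in terms of $\|w\|_{C^{1,\alpha}_0}$. Finally,
\begin{equation}\label{eq:Nend}
\sup_{M_\infty}\frac NV+\int_{M\setminus M_\infty}N\le C_\infty,
\end{equation}
where $C_\infty$ depends only on the data in a neighbourhood of $M_\infty$.
\end{proposition}

\begin{proof}
\emph{Existence and positivity.} Let $\chi=(\Lambda+\rho^{-1})^{-n/2}$ with $\Lambda\ge1$. Since $\frac n2+1<n$, we have $\Delta\chi\le0$ outside a compact set independent of $\Lambda$. On that set $|\Delta\chi|\le C\chi/\Lambda$, and on all of $M$ we have $|K||d\chi|\le C\chi/\Lambda$ because $\tau>1$. So for a fixed large $\Lambda$ the adjoint $\mathcal P^*=\Delta+\nabla_{Kw}-n$ satisfies
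\begin{equation}\label{eq:chi}
(n-1)\chi\le-\mathcal P^*\chi\le C\chi .
\end{equation}
As $\rho^{\tau-1}\chi\in L^1$, we may use $\chi$ as a test function against functions of size $O(\rho^{\tau-1})$.

Suppose that $\mathcal P\psi=0$ and that the negative part $\psi_-$ is $O(\rho^{\tau-1})$. Kato's inequality gives $\mathcal P\psi_-\ge0$ weakly, so $\int\psi_-\mathcal P^*\chi\ge0$ and hence $\psi_-=0$. In particular $\mathcal P$ is injective on $C^{2,\alpha}_{\tau-1}$. Being a compact perturbation of $\Delta-n$, it is an isomorphism onto $C^{0,\alpha}_{\tau-1}$. This space contains $\mathcal PV$, so $N$ exists and is unique. The same argument gives $N\ge0$, and then $N>0$ by the strong maximum principle. Testing $\mathcal P(N-V)=-\mathcal PV$ with $\chi$, which equals a constant $\chi_0$ off $M_\infty$, we obtain
\begin{equation}\label{eq:tested}
n\chi_0\int_{M\setminus M_\infty}N-\int_{M_\infty}(N-V)\mathcal P^*\chi=\int_{M_\infty}\big(\chi(\Delta V-nV)+V\nabla_{Kw}\chi\big)\le C .
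\end{equation}

\emph{The estimate on $M_\infty$.} From $\langle dV,dV_0\rangle_b=VV_0-1$ we find that at infinity, uniformly in $p$,
\[
(\Delta-n)(\rho^\tau V)=\big(\tau(\tau-n-1)+o(1)\big)\rho^\tau V+2\tau\rho^{\tau+1}.
\]
Since $\tau+1<n$, it follows from \eqref{eq:rho} that for a fixed large $\Lambda'$ the function $\omega=\rho^\tau V+\Lambda'\rho^{\tau+1}$ satisfies $(\Delta-n)\omega\le-c\omega$ near infinity. It is uniformly comparable to $\rho^\tau V$.

We claim that $\sup_{M_\infty}|N-V|/\omega$ is bounded in terms of the data near $M_\infty$. If not, there are choices of $w_j$, $p_j$, $t_j$ and of the remaining part of the manifold for which this supremum $m_j$ tends to infinity. Let $\psi_j=(N-V)/m_j$ for the $j$-th choice, and pick $x_j\in M_\infty$ with $|\psi_j(x_j)|/\omega_j(x_j)\to1$. We pass to subsequences freely.

If $x_j\to\infty$, identify the unit balls about $x_j$ by isometries of $b$, and divide $\psi_j$ and $\omega_j$ by $\omega_j(x_j)$. By the interior H\"older estimate we get locally uniform limits $\psi$ and $\omega_\infty$. They satisfy $(\Delta^b-n)\psi=0$, $(\Delta^b-n)\omega_\infty<0$ and $|\psi|\le\omega_\infty$, with equality at the centre. This contradicts the maximum principle.

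If $x_j$ stays bounded, the Harnack inequality for $N$ bounds $\psi_j$ also near $\partial M_\infty$. So $\psi_j$ converges locally uniformly on $M_\infty$ to some $\psi\not\equiv0$, and $\psi\ge0$ because $N>0$. Divide \eqref{eq:tested} by $m_j$. By \eqref{eq:chi} and dominated convergence, $\int_{M_\infty}\psi\chi\le0$. This contradiction proves the claim.

The claim and \eqref{eq:tested} give \eqref{eq:Nend}. The Harnack inequality on compact sets, whose constant involves $w$ only through $|w|\le1$, gives the first two bounds in \eqref{eq:Nbounds}. The remaining assertions follow from interior $W^{1,2n}$ and Schauder estimates.
\end{proof}

\section{A regularized coupled system}\label{sec:system}

Fix a background with $|p|<1$, and let $0<\epsilon\le1-|p|$, so that $\epsilon\le V$. Let $\zeta:M\to[0,1]$ be smooth with compact support. We require the $C^2$ norm of $\zeta$ to be below a fixed constant, large enough that $\zeta$ can be taken equal to $1$ on any given compact set. Writing $\phi=f-f_0$, we consider the problem
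\begin{equation}\label{eq:system}
\begin{gathered}
\div X=N(\tr K+\epsilon\zeta\phi),\qquad \Delta N-\div(KX)=nN,\\
N>0,\qquad N-V\in C^{2,\alpha}_{\tau-1},\qquad \phi\in C^{3,\alpha}_{\tau+1}.
\end{gathered}
\end{equation}
The first equation says that $h=\epsilon\zeta\phi$. Solutions are smooth by elliptic regularity.

\begin{theorem}[Existence of entire solutions]\label{thm:existence}
There is a compact set $\Omega$, independent of $\epsilon$, such that \eqref{eq:system} has a solution whenever $\zeta=1$ on $\Omega$. The solution satisfies $|\phi|\le2$ outside $\Omega$. For fixed $p$ and $\epsilon$, the norm $\|\phi\|_{C^{3,\alpha}_{\tau+1}}$ is bounded independently of $\zeta$.
\end{theorem}

\subsection{A priori estimates}

Here $(N,f)$ is any solution of \eqref{eq:system}, so that \eqref{eq:Nbounds} holds. Let $\m(a)=a^2/(1+a)$ for $a\ge0$. This function is convex and $a\m'(a)\le2\m(a)$. Hence, for each $\delta\in(0,1)$,
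\begin{equation}\label{eq:young}
\m'(a)a'\le\delta\m(a)+C_\delta\m(a'),\qquad\text{and}\qquad \rho^\tau a\le\delta\m(a)+C_\delta\rho^{2\tau}\ \text{ where }\rho^\tau\le\delta/2 .
\end{equation}

\begin{lemma}\label{lem:energy}
There is a compact set $\Omega_0$, independent of $p,\epsilon,\zeta$, such that for $0<k\le\infty$ the truncation $\phi_k=\max\{-k,\min\{\phi,k\}\}$ satisfies
\[
\int_M\m(V|\phi_k|)\le C\Big(1+\int_{\Omega_0}|\phi_k|\Big).
\]
\end{lemma}

\begin{proof}
Extend $Y$ to $M$ by a cut-off supported so far out that $|Y|\le(1-c)N$. Then $|\div Y|\le C\rho^\tau V$. We claim that
\begin{equation}\label{eq:monotone}
\langle X-Y,\nabla\phi\rangle\ge c\,\m(V|d\phi|)-C\rho^{2\tau}.
\end{equation}
With $z_0=N\nabla f_0$, which is bounded, and $\xi=N\nabla\phi$, the left side equals $\langle\w(z_0+\xi)-Y/N,\xi\rangle$. This is at least $c|\xi|-C$, which proves \eqref{eq:monotone} on any fixed compact set. Near infinity $Y/N=\w(z_0)+O(\rho^\tau)$, while $\langle\w(z_0+\xi)-\w(z_0),\xi\rangle\ge c\,\m(|\xi|)$ because $D\w>0$. There \eqref{eq:monotone} follows from \eqref{eq:young}.

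Multiply $\div(X-Y)$ by $\phi_k$ and integrate. The boundary terms vanish in the limit, and $\epsilon\zeta\phi\phi_k\ge0$. Therefore
\begin{equation}\label{eq:energy}
\int_M\m(V|d\phi_k|)\le C+C\int_M\rho^\tau V|\phi_k| .
\end{equation}
A second integration by parts, in which the term containing $|dV|^2$ has a favourable sign, gives
\begin{align*}
\int_M\m(V|\phi_k|)\,\Delta\log V&=-\int_M\m'(V|\phi_k|)\,\langle d(V|\phi_k|),d\log V\rangle\\
&\le C\int_M\m'(V|\phi_k|)\,V|d\phi_k| .
\end{align*}
Outside a fixed compact set $\Delta\log V\ge1$. The lemma follows by combining this with \eqref{eq:energy} and absorbing terms by means of \eqref{eq:young}.
\end{proof}

\begin{lemma}\label{lem:degiorgi}
There is $\delta_0>0$ with the following property. If $x_0\in M$, $k\ge0$, and the set $\{V(x_0)|\phi|>k\}\cap B_2(x_0)$ has volume at most $\delta_0$, then $V(x_0)|\phi|\le k+1$ on $B_1(x_0)$.
\end{lemma}

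\begin{proof}
We use De Giorgi's iteration. Put $F=\pm V(x_0)\phi$ and $Z=\pm X/V(x_0)$, with the same sign. On $B_2(x_0)$ we have $|Z|\le C$ and $\langle Z,\nabla F\rangle\ge c|dF|-C$, and $\div Z\ge-C$ where $F\ge0$. Let $k_j=k+1-2^{-j}$ and $r_j=1+2^{-j}$, and let $a_j$ be the volume of $\{F>k_j\}\cap B_{r_j}(x_0)$. Let $G$ be $0$ below $k_j$, $1$ above $k_{j+1}$, and linear in between. Let $\chi$ be a cut-off between the radii $r_{j+1}$ and $r_j$. Testing $\div Z$ with $\chi G(F)$ gives $\int|d(\chi G(F))|\le C2^ja_j$. By the Sobolev inequality, $a_{j+1}\le(C2^ja_j)^{n/(n-1)}$. Hence $a_j\to0$ if $a_0$ is small.
\end{proof}

\begin{lemma}\label{lem:height}
There is a constant $k_0\ge1$ such that $V|\phi|\le k_0+1$ outside the compact set $\Omega=\{V\le k_0\}$. If $\zeta=1$ on $\Omega$, then $V|\phi|\le C/\epsilon$ on $M$.
\end{lemma}

\begin{proof}
Lemma \ref{lem:energy} gives $\int\m(V|\phi_1|)\le C$. If $V(x_0)\ge k_0$, then $V|\phi_1|\ge ck_0$ on the set $\{V(x_0)|\phi|>k_0\}\cap B_2(x_0)$. For large $k_0$ this set therefore has volume at most $\delta_0$, and Lemma \ref{lem:degiorgi} gives the first assertion. In particular $|\phi|\le2$ and $|f|\le C$ outside $\Omega$.

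If $\sup f$ exceeds this bound, it is attained at a point of $\Omega$. There $\div X=u^2\Delta f\le0$, so $\epsilon\phi\le|\tr K|$. The infimum is treated in the same way, and $f_0$ is bounded.
\end{proof}

The next estimate uses both equations of the system. The localization follows the method of Korevaar \cite{Korevaar}.

\begin{proposition}\label{prop:gradient}
If $\sup_MV|\phi|\le\Lambda$, then
\[
\sup_MW+\|V\phi\|_{C^{3,\alpha}_0}+\|N/V-1\|_{C^{2,\alpha}_\tau}\le C(\Lambda).
\]
\end{proposition}

\begin{proof}
Constants may now depend on $\Lambda$. Let $T=\tr A=\tr K+\epsilon\zeta\phi$. Since $\epsilon\le V$ and $\nabla_wf\ge0$, we have $|T|\le C$ and $\nabla_wT\ge-C$.

\emph{A differential inequality for $v$.} Define
\[
a=(1+|w|^2)g-2w\otimes w,\qquad \mathcal G\psi=N^{-1}\div(Na\nabla\psi),\qquad \eta=|w|^2\nabla v-(\nabla_wv)w .
\]
The tensor $a$ has the positive eigenvalues $\gamma$, along $w$, and $1+|w|^2$. By \eqref{eq:first},
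\[
\nabla_XX=N^2(Aw-\eta),\qquad \nabla\log N=Aw+\onabla v,\qquad Na\nabla v=\nabla N-N^{-1}\nabla_XX .
\]
We take the divergence of the last identity, using
\begin{align*}
\Delta N&=N\big(n+(\div K)(w)+\langle K,A\rangle\big),\\
\div(\nabla_XX)&=\nabla_iX_j\nabla^jX^i+\nabla_X(NT)+\Ric(X,X),\\
\nabla_iX_j\nabla^jX^i&=N^2\big(|A|^2-2\langle\eta,\nabla v\rangle\big).
\end{align*}
The result is
\begin{gather*}
\mathcal Gv=n+(\div K)(w)+\langle K,A\rangle-\Ric(w,w)-T\nabla_w\log N-\nabla_wT+\mathcal B,\\
\mathcal B=-|A|^2+2\langle\eta,\nabla v\rangle+\langle Aw+\onabla v,Aw-\eta\rangle .
\end{gather*}
Choose an orthonormal frame with $w=|w|e_1$. Write $\nabla v=(v_1,v')$, $A'=(A_{1i})_{i\ge2}$ and $A''=(A_{ij})_{i,j\ge2}$. Then $\onabla v=(\gamma v_1,v')$ and $\eta=(0,|w|^2v')$, and so
\begin{align*}
\mathcal B-a(dv,dv)={}&-\gamma\big(A_{11}^2-|w|A_{11}v_1+v_1^2\big)-|A''|^2\\
&-(1+\gamma)|A'|^2+\gamma|w|\langle A',v'\rangle-|v'|^2\\
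\le{}&-\tfrac12\big(\gamma v_1^2+|v'|^2+|A'|^2\big)-|A''|^2 .
\end{align*}
The remaining entry is controlled because $A_{11}=T-\tr A''$. Put $\Theta^2=|A|^2+a(dv,dv)$. By \eqref{eq:first}, $|d\log N|+|\nabla w|\le C\Theta$. We conclude that
\begin{equation}\label{eq:bochner}
\mathcal Gv\le a(dv,dv)-c\,\Theta^2+C .
\end{equation}

\emph{The bound for $W$.} Fix $x_0$ and put $F=V(x_0)(f-f(x_0))$. Then $|F|\le\Lambda_1$ on $B_2(x_0)$ for some $\Lambda_1=C(\Lambda)$. Since $Na\nabla f=w$, on this ball
\[
|\mathcal GF|\le C\Theta,\qquad a(dF,dF)=V(x_0)^2N^{-2}(W^2-1)\ge c(W^2-1).
\]
Let $\chi$ be a cut-off supported in $B_2(x_0)$ with $\chi(x_0)=1$, so that $|\mathcal G\chi|\le C(1+\Theta)$. At a maximum point of $\Psi=\log\chi-v+F^2/(8\Lambda_1^2)$ we have $d\Psi=0$, which implies
\[
a(dv,dv)\le\frac{a(dF,dF)}{8\Lambda_1^2}+\frac C{\chi^2}.
\]
By \eqref{eq:bochner}, at the same point
\[
0\ge\mathcal G\Psi\ge\frac{a(dF,dF)}{8\Lambda_1^2}+c\,\Theta^2-\frac{C(1+\Theta)}\chi-\frac C{\chi^2}.
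\]
Hence $\chi W\le C$ there. As $V(x_0)e^\Psi$ is comparable to $\chi W$, we get $W(x_0)\le C$.

\emph{Higher derivatives.} With $\widehat N=N/V(x_0)$, the first equation reads $\div\big(\widehat N\w(\widehat N\nabla F)\big)=\widehat NT$, and it is now uniformly elliptic. Differentiating it in coordinates and using \eqref{eq:Nbounds}, we see that each $\partial_kF$ solves a uniformly elliptic equation in divergence form whose source is the divergence of a field bounded in $L^{2n}$. By \cite[Theorem 8.24]{GT}, $dF$ is bounded in $C^{0,\alpha'}$ on a smaller ball, for some $\alpha'\in(0,\alpha]$. We now apply Schauder estimates to the two equations in turn. They bound $\widehat N$ in $C^{1,\alpha'}$, then $F$ and $\widehat N$ in $C^{2,\alpha'}$, and then $F$ in $C^{3,\alpha'}$. One more round gives the exponent $\alpha$. The weighted bound for $N$ follows from Proposition \ref{prop:lapse}.
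\end{proof}

\subsection{Proof of Theorem \ref{thm:existence} by a fixed point argument}

In this subsection constants may depend on $p$. Given a vector field $z\in C^{1,\alpha}_0$, let $N$ be the function that Proposition \ref{prop:lapse} associates with $\w(z)$. Define
\begin{align*}
H_N\psi&=N\Hess\psi+dN\otimes d\psi+d\psi\otimes dN-\langle dN,d\psi\rangle g,\\
L\psi&=\langle D\w(z),H_N\psi\rangle+n\gamma(z)\langle dN,d\psi\rangle .
\end{align*}
If $z=N\nabla f$, then $Lf=N^{-1}\div X$, by the description of the eigenvalues of $D\w$.

\begin{lemma}\label{lem:linear}
\textup{(i)} For $0<\delta\le\tau$, the map $L-\epsilon\zeta:C^{3,\alpha}_{\delta+1}\to C^{1,\alpha}_\delta$ is an isomorphism. Its inverse is bounded in terms of $\delta$ and $\|z\|_{C^{1,\alpha}_0}$.

\textup{(ii)} For $0\le\delta\le\tau-1$, the norm $\|Lf_0\|_{C^{1,\alpha}_{\delta+1}}$ is bounded in terms of $\|z-V\nabla f_0\|_{C^{1,\alpha}_\delta}$.
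\end{lemma}

\begin{proof}
(i) The operator $\rho L$ is uniformly elliptic, with coefficients in $C^{1,\alpha}_0$ and no zeroth order term. Let $\psi=V^{-1-\delta}$. Since $|d\log V|\to1$ at infinity,
\[
H_N\psi=(1+\delta)N\psi\big(\delta\,d\log V\otimes d\log V+o(1)\big),\qquad \langle dN,d\psi\rangle=-(1+\delta)N\psi\,(1+o(1)).
\]
As $D\w\le\gamma$ and $\delta<n$, it follows that $L\psi\le-c\rho^\delta$ outside a compact set $\Omega_1$. Solve $(L-\epsilon\zeta)\phi=F$ with zero boundary values on a large domain. Comparison gives
\[
|\phi|\le C\big(\|F\|_{C^0_\delta}+\sup\nolimits_{\Omega_1}|\phi|\big)\rho^{\delta+1}.
\]
Choose a compact domain $\Omega_2\supset\Omega_1$ with $C\rho^{\delta+1}\le\frac12$ on its boundary. The maximum principle estimate $\sup_{\Omega_2}|\phi|\le\sup_{\partial\Omega_2}|\phi|+C'\|F\|_{C^0_\delta}$ then bounds $\sup_{\Omega_1}|\phi|$. Exhaustion and Schauder estimates give existence with the stated bound, and the maximum principle gives uniqueness.

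(ii) Only type I needs an argument. In the model, $V_0^{-1}H_{V_0}$ is the Hessian of the metric $V_0^{-2}b$. This is the metric of a round hemisphere, and $f_0$ extends smoothly to its closure. Hence $H_{V_0}f_0=O(\rho)$. Also $\langle dV_0,df_0\rangle_b=O(\rho)$, since $\langle dV_0,d(V_1/V_0)\rangle_b=V_1/V_0^2$. Both estimates hold with all derivatives, and $Lf_0=0$ in the model. On $M$, the quantities $H_Nf_0$ and $\langle dN,df_0\rangle$ differ from their model values by elements of $C^{1,\alpha}_\tau$, while $D\w(z)$ and $\gamma(z)$ differ from theirs by elements of $C^{1,\alpha}_\delta$. This proves (ii).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:existence}]
Take $\Omega$ from Lemma \ref{lem:height}. For $t\in[0,1]$ replace $(K,\theta)$ by $(tK,t\theta)$. Given a vector field $\xi\in C^{1,\alpha}_{\tau-1}$, put $z=V\nabla f_0+\xi$ and form $N$ and $L$. By Lemma \ref{lem:linear} there is a unique $\phi\in C^{3,\alpha}_{\tau+1}$ with
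\begin{equation}\label{eq:fixed}
(L-\epsilon\zeta)\phi=t\tr K-Lf_0 .
\end{equation}
Set $\mathcal T(\xi,t)=N\nabla(f_0+\phi)-V\nabla f_0$. This map sends bounded sets to bounded subsets of $C^{2,\alpha}_\tau$, which are precompact in $C^{1,\alpha}_{\tau-1}$. It is continuous, by this compactness and uniqueness for the two linear problems. Moreover $\mathcal T(\cdot,0)=0$, since $f_0=0$ when $t=0$.

A fixed point of $\mathcal T(\cdot,t)$ gives a solution of \eqref{eq:system} for $(tK,t\theta)$. By Lemma \ref{lem:height} and Proposition \ref{prop:gradient}, all fixed points are bounded in $C^{1,\alpha}_0$, independently of $t$ and $\zeta$. If they are bounded in $C^{1,\alpha}_\delta$ with $0\le\delta\le\tau-1$, then \eqref{eq:fixed} and Lemma \ref{lem:linear} bound $\phi$ in $C^{3,\alpha}_{\delta+2}$, and hence $\xi$ in $C^{1,\alpha}_{\delta+1}$. After finitely many steps, $\xi$ is bounded in $C^{1,\alpha}_{\tau-1}$ and $\phi$ in $C^{3,\alpha}_{\tau+1}$. The Leray--Schauder theorem \cite[Theorem 11.6]{GT} provides a fixed point for $t=1$.
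\end{proof}

\section{A formula for the mass}\label{sec:formula}

For $s>0$ let
\[
\Phi(s)=n\big((n-1)s^{n+1}-(n+1)s^{n-1}+2\big).
\]
Then $\Phi(1)=0$ and $\Phi'(s)=n(n^2-1)s^{n-2}(s^2-1)$, so $\Phi>0$ for $s\ne1$. We shall also use
\begin{equation}\label{eq:Phi}
s^{n-3}+s^{n-1}\le C(1+\Phi(s)),\qquad \Phi(s)\ge\tfrac32\ \text{ if }s^2\le\tfrac12 .
\end{equation}

\begin{lemma}\label{lem:identity}
Let $N>0$, $f$ and $s>0$ be arbitrary smooth functions on an initial data set. Put $\tg=s^2\og$, $S=s^{n-1}$, $\mathcal R=\Delta N-\div(KX)-nN$ and
\begin{align*}
\mathcal D&=2(\mu-J(w))+|Q|^2-h^2+2N^{-1}\div(hX)\\
&=2(\mu-J(w))+|Q|^2+h^2+2h\tr K+2\nabla_wh,\\
\mathcal F&=N(S-1)\onabla v-N\onabla S-QX .
\end{align*}
Then
\begin{equation}\label{eq:identity}
\begin{split}
Ns^{n+1}\big(\Scal^{\tg}+n(n-1)\big)={}&NS\mathcal D+N\Phi(s)+n(n-1)NS|d\log s|_{\og}^2\\
&-2(S-1)\mathcal R+2\div\mathcal F .
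\end{split}
\end{equation}
\end{lemma}

\begin{proof}
The Einstein tensor $G$ of the static spacetime \eqref{eq:static} satisfies $2G(\partial_t,\mathbf n)=N\Scal^{\og}$. Since $\partial_t=N\mathbf n-X$, the Gauss and Codazzi equations of the graph give
\[
N\Scal^{\og}=N\big(\Scal^g+(\tr A)^2-|A|^2\big)-2(\div A-d\tr A)(X).
\]
Insert $A=K+Q$ and use $\div(QX-hX)=(\div Q-dh)(X)+N(\langle Q,A\rangle-h\tr A)$. This yields
\begin{equation}\label{eq:SY}
N\big(\Scal^{\og}+n(n-1)\big)=N\mathcal D-2\div(QX),
\end{equation}
which is a form of the generalized Schoen--Yau identity of \cite{BK}. By \eqref{eq:first} we have $QX=\nabla N-KX-W\onabla u$, and hence
\begin{equation}\label{eq:QX}
\div(QX)=nN+\mathcal R-W\Delta^{\og}u .
\end{equation}
The conformal transformation law for the scalar curvature can be written as
\[
s^{n+1}\Scal^{\tg}=S\Scal^{\og}-2\Delta^{\og}S+n(n-1)S|d\log s|_{\og}^2 .
\]
Multiply it by $N$ and substitute \eqref{eq:SY}. Write $S\div(QX)=\div(QX)+(S-1)\div(QX)$, and use \eqref{eq:QX} in the second summand. Since
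\[
(S-1)W\Delta^{\og}u-N\Delta^{\og}S=\div\big(N(S-1)\onabla v-N\onabla S\big),
\]
we arrive at \eqref{eq:identity}.
\end{proof}

\begin{proposition}\label{prop:formula}
Fix a background, where $|p|=1$ is allowed. Let $N>0$ and $f$ be smooth, with $N/V-1\in C^{2,\alpha}_\tau$ and $V(f-f_0)\in C^{3,\alpha}_\tau$. Suppose that $\mathcal R=0$ and that $h$ has compact support. Then for every $y\in C^\infty_c(M,\mathbb R^2)$ there is a positive $s\in1+C^{2,\alpha}_\tau$ such that $\tg=s^2\og$ satisfies \eqref{eq:target}, and
\begin{equation}\label{eq:formula}
\begin{split}
\Ham(V,Y)=\M_{\tg}(u_0)+\int_MN\Big[&\Phi(s)+S(\mathcal D-D_{\og})\\
&+n(n-1)\big(|y|^2s^{n+1}+S|d\log s|_{\og}^2\big)\Big].
\end{split}
\end{equation}
Here the mass of $\tg$ is taken with respect to $\ob$, and $\M_{\tg}(u_0)\ge0$.
\end{proposition}

\begin{proof}
We have $\og-\ob\in C^{2,\alpha}_\tau$. By \eqref{eq:Xi}, $\og$ is asymptotically hyperbolic once the chart is composed with $\Xi$, which is the identity for type II. Let $\overline\rho$ be the weight of this chart.

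We solve \eqref{eq:yamabe} for $g'=\og$. A large constant $\Lambda$ is a supersolution. Since $\Delta^{\og}\overline\rho=(2-n+o(1))\overline\rho$ and $\tau>1$, for large $k$ the functions $\max\{0,1-k\overline\rho\}$ and $\min\{\Lambda,1+k\overline\rho\}$ are a weak subsolution and a weak supersolution. There is a smooth solution $\psi$ between them, and it is positive by the strong maximum principle. At infinity $\Delta^{\og}(\psi-1)=(n+o(1))(\psi-1)+O(\rho^\tau)$. Comparison with $\overline\rho^{\,\tau}$ and Schauder estimates give $\psi-1\in C^{2,\alpha}_\tau$. We take $s=\psi^{2/(n-2)}$. Then $\M_{\tg}(u_0)\ge0$ by Proposition \ref{prop:comparison} and \eqref{eq:Xi}.

By \eqref{eq:identity} and \eqref{eq:target}, it remains to show that
\begin{equation}\label{eq:flux}
\M_{\tg}(u_0)=\Ham(V,Y)+2\lim_{r\to\infty}\int_{\{|x|=r\}}\langle\mathcal F,\nu\rangle .
\end{equation}
We obtain this by linearizing \eqref{eq:identity}. Multiply the difference between $(g,K,N,f,s)$ and the model tuple $(b,0,V,f_0,1)$ by a cut-off which is supported far out and equals $1$ near infinity. This gives a variation of the model on all of $\mathbb H^n$, and we denote derivatives in its direction by a dot. In the model, the quantities $\mu$, $J$, $Q$, $\mathcal R$, $\mathcal F$, $S-1$, $\Phi$, $\Phi'$ and $\Scal^{\tg}+n(n-1)$ all vanish. As $Y$ is a Killing field, the derivative of \eqref{eq:identity} is
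\[
V\,D\Scal_{\ob}(\dot{\tg})=V\,D\Scal_b(\dot g)-2\div_b\big((\dot K-(\tr_b\dot K)b)Y\big)+2\div_b(\dot{\mathcal F}+\dot hY).
\]
Integrate over $\{|x|\le r\}$, using $V\,dV^b=u_0\,dV^{\ob}$ and the identity \eqref{eq:U} for both $b$ and $\ob$. We find that the flux of $\mathbb U_{\ob}(u_0,\dot{\tg})$ through $\{|x|=r\}$ equals the flux that defines $\Ham(V,Y)$ plus twice the flux of $\dot{\mathcal F}+\dot hY$. By Taylor's formula, near infinity
\[
\tg-\ob-\dot{\tg}=O(\rho^{2\tau})\ \text{ in }C^1,\qquad \mathcal F+hX-(\dot{\mathcal F}+\dot hY)=O(\rho^{2\tau-1}).
\]
These errors change the fluxes by $O(r^{n-2\tau})$, and so does computing the flux of $\mathcal F$ with $g$ instead of $b$. Since $h=0$ near infinity, \eqref{eq:flux} follows.
\end{proof}

\section{The positive mass theorem}\label{sec:pmt}

We use the first component of $y$ to absorb the capillarity term. The second component, called $\ell$, is needed only in Section \ref{sec:ends}.

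\begin{proposition}\label{prop:lower}
Let $(M,g,K)$ be asymptotically anti-de Sitter and let $\ell\in C_c^\infty(M)$. Fix a background of type I and a function $\zeta$ as in Theorem \ref{thm:existence}. For small $\epsilon$, let $(N,f)$ solve \eqref{eq:system}. Then there is a function $s>0$ such that
\[
E+\theta\mathbf P_1\ge\int_MN\Big[\tfrac12\Phi(s)+\ell^2s^{n+1}+s^{n-1}\Big(2(\mu-|J|)-\frac{4|d\ell|^2}{1+2\ell^2}\Big)\Big]-C\epsilon,
\]
where $C$ may depend on $\zeta$ but not on $\epsilon$.
\end{proposition}

\begin{proof}
By \eqref{eq:Nbounds} we can choose $\kappa>0$, independent of $\epsilon$, with $4\kappa^2\le N$. Apply Proposition \ref{prop:formula} with $y=(y_1,\ell)$, where $y_1=\kappa\sqrt\epsilon\,\zeta\phi$. Recall that $h=\epsilon\zeta\phi$, that $\nabla_wf=N|df|_{\og}^2$, and that $|\phi|\le2$ wherever $d\zeta\ne0$. Hence
\[
\nabla_wh\ge\epsilon\big(\zeta N|df|_{\og}^2-C\big),\qquad |dy_1|_{\og}^2\le2\kappa^2\epsilon\big(\zeta|df|_{\og}^2+C\big),\qquad |h\tr K|\le C\sqrt\epsilon\,|y_1| .
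\]
Since $\og\ge g$, it follows that
\[
\mathcal D-D_{\og}\ge2(\mu-|J|)-\frac{4|d\ell|^2}{1+2\ell^2}-C\big(\epsilon+\sqrt\epsilon\,|y_1|\big)\mathbf 1_{\supp\zeta}.
\]
By Young's inequality and \eqref{eq:Phi},
\[
Cs^{n-1}\big(\epsilon+\sqrt\epsilon\,|y_1|\big)\le y_1^2s^{n+1}+C'\epsilon\,(1+\Phi(s)).
\]
We insert this in \eqref{eq:formula}, take $C'\epsilon\le\frac12$, and use $\int_{\supp\zeta}N\le C$.
\end{proof}

\begin{theorem}[Positive mass theorem]\label{thm:main}
Let $(M,g,K)$ be an asymptotically anti-de Sitter initial data set of dimension $n\ge3$ satisfying the dominant energy condition. Then
\[
E+\mathbf L(p,q)\ge|\mathbf C\cdot p+\mathbf P\cdot q|
\]
for all orthogonal $p,q\in\mathbb R^n$ with $|p|,|q|\le1$. In particular $E\ge|\mathbf C|$, $E\ge|\mathbf P|$ and $E\ge|\mathbf L_{ij}|$.

If $E=|\mathbf C|$, and so in particular if $E=0$, then $(M,g)$ embeds isometrically in anti-de Sitter spacetime as an entire spacelike graph with second fundamental form $K$.
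\end{theorem}

\begin{proof}
\emph{The inequality.} Proposition \ref{prop:lower} with $\ell=0$ and $\epsilon\to0$ gives $E+\theta\mathbf P_1\ge0$, for $|\theta|<1$ and in every chart at infinity. Let $p\perp q$ with $|p|,|q|<1$, and put $V=V_0+p\cdot x$ and $U=q\cdot x$. These functions are orthogonal for the Lorentzian product on $\mathcal N$. So an isometry of $b$ transforms $V$ into $\sqrt{1-|p|^2}\,V_0$ and $U$ into $|q|V_1$. Therefore
\[
E+\mathbf C\cdot p+\mathbf P\cdot q+\mathbf L(p,q)=\Ham(V,V\nabla^bU-U\nabla^bV)\ge0 .
\]
Applying this also to $(-p,-q)$ and using continuity, we obtain the inequality.

\emph{An estimate in the case of equality.} Suppose that $E=|\mathbf C|$. Choose a unit vector $p_*$ such that $V_*=V_0+p_*\cdot x$ satisfies $\M_g(V_*)=0$. For small $\epsilon$ we use the background of type II with $p=(1-\epsilon)p_*$, so that $\M_g(V)=\epsilon E$. Let $(N,f)$ be given by Theorem \ref{thm:existence}. For fixed $\epsilon$ we have $f=O(\rho^{\tau+1})$ and $w=O(\rho^\tau)$, uniformly in $\zeta$. We may therefore take $\zeta=1$ on a set which contains $\{\rho\ge\epsilon\}$ and is so large that
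\begin{equation}\label{eq:cutoff}
|f\,\nabla_w\zeta|+Nf^2|d\zeta|^2\le\rho^{2\tau}.
\end{equation}

Since $\inf V\to0$ as $\epsilon\to0$, we need a weight in $y$. Let $\sigma^2=V/(V+c_0)$. Outside a fixed compact set $|d\log V|\le\frac65$, and on that set $V\ge c$. So for a fixed small $c_0>0$ we have $|d\log\sigma|\le\frac35$ on $M$. Choose $\kappa>0$, independent of $\epsilon$, with $16\kappa^2\sigma^2\le N$, and let $y=(\kappa\sqrt\epsilon\,\sigma\zeta f,0)$. The inequality $(a_1+a_2)^2\le\frac43a_1^2+4a_2^2$ gives
\[
D_{\og}\le\frac{2|y|^2}{1+2|y|^2}+2\epsilon N\big(\zeta|df|_{\og}^2+f^2|d\zeta|^2\big).
\]
Together with \eqref{eq:cutoff} and the dominant energy condition, this implies
\[
\mathcal D-D_{\og}\ge-\frac{2|y|^2}{1+2|y|^2}-C\sqrt\epsilon\,\rho^\tau\sigma^{-1}|y|-2\epsilon\rho^{2\tau}.
\]
We multiply by $S$ and estimate the terms. Distinguishing the cases $s^2\ge\frac12$ and $s^2\le\frac12$ in the first line, and using \eqref{eq:Phi} in both, we have
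\begin{align*}
S\,\frac{2|y|^2}{1+2|y|^2}&\le4|y|^2s^{n+1}+\tfrac13\Phi(s),\\
S\big(C\sqrt\epsilon\,\rho^\tau\sigma^{-1}|y|+2\epsilon\rho^{2\tau}\big)&\le|y|^2s^{n+1}+C'\epsilon\rho^{2\tau}\sigma^{-2}(1+\Phi(s)).
\end{align*}
Both $\sigma^{-2}$ and $N\sigma^{-2}$ are at most $C/\rho$. Thus $\rho^{2\tau}\sigma^{-2}$ is bounded and $N\rho^{2\tau}\sigma^{-2}$ has bounded integral. As $n(n-1)\ge6$, formula \eqref{eq:formula} yields, for small $\epsilon$,
\begin{equation}\label{eq:small}
\int_MN\big(\Phi(s)+\epsilon\sigma^2\zeta^2f^2s^{n+1}\big)\le C\epsilon .
\end{equation}

\emph{Removing the regularization.} Consider a fixed compact set. By \eqref{eq:small}, the part where $s\le\frac12$ has volume $O(\epsilon)$, and $f$ is bounded in $L^2$ on the rest. Hence the part where $|f|>k$ has volume at most $C(\epsilon+k^{-2})$. Lemma \ref{lem:degiorgi} now bounds $f$ on $\Omega_0$, uniformly for small $\epsilon$. Lemma \ref{lem:energy} with $k=\infty$ gives $\int\m(V|f|)\le C$, and Lemma \ref{lem:degiorgi} then gives $\sup V|f|\le C$.

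By Proposition \ref{prop:gradient}, a subsequence converges as $\epsilon\to0$ to a smooth solution $(N,f)$ of \eqref{eq:system0} with
\[
N\ge cV_*,\qquad N/V_*-1\in C^{2,\alpha}_\tau,\qquad V_*f\in C^{3,\alpha}_0,\qquad \m(V_*|f|)\in L^1 .
\]
By interpolation, $V_*f$ tends to zero at infinity together with three derivatives. Consequently $u/V_*\to1$ and $\Delta u/u\to n$. The first equation of \eqref{eq:system0} can be written as
\[
\Delta(uf)-\frac{\Delta u}{u}\,uf=W\tr K=O(\rho^\tau).
\]
Comparison with $\rho^\tau$ gives $uf=O(\rho^\tau)$. Schauder estimates for $\div(u^2\nabla f)=N\tr K$ then give $V_*f\in C^{3,\alpha}_\tau$.

\emph{The embedding.} Apply Proposition \ref{prop:formula} to the limit, with the background $(V_*,0)$ and $y=0$. The left side of \eqref{eq:formula} is zero and every term on the right is nonnegative. Hence $s=1$, $A=K$ and $\M_{\og}(V_*)=0$. By Proposition \ref{prop:comparison} there is an isometry $\iota:(M,\og)\to\mathbb H^n$, and $\Delta^{\og}u=nu$ by \eqref{eq:QX}.

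Two charts at infinity agree, after composing one of them with an isometry of $b$, up to a displacement whose length tends to zero; see \cite[Theorem 3.3]{CN} and the proof of \cite[Theorem 2.3]{CH}. Since $|d\log V_*|_b=1$, we may thus choose $\iota$ so that $u/(V_*\circ\iota)\to1$ at infinity. This is a quotient of two positive solutions of $\Delta^{\og}\psi=n\psi$, so it equals $1$ by the maximum principle.

The spacetime \eqref{eq:static} is therefore $(\mathbb R\times\mathbb H^n,-V_*^2dt^2+b)$, which is a Poincar\'e patch of anti-de Sitter spacetime $(\mathbb R\times\mathbb H^n,-V_0^2dt^2+b)$. The graph of $f$ has fundamental forms $g$ and $K$. In the global static coordinates, its projection to $\mathbb H^n$ does not decrease lengths. As $g$ is complete, this projection is a covering map and hence a diffeomorphism.
\end{proof}

\section{Trapped boundaries and other ends}\label{sec:ends}

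The function $\ell$ in Proposition \ref{prop:lower} can serve as a shield in the sense of Lesourd, Unger and Yau \cite{LUY}. For a boundary component $\Sigma$, let $H$ be the tangential divergence of the unit normal pointing into $M$.

\begin{theorem}\label{thm:ends}
Let $(M,g,K)$ be a complete initial data set of dimension $n\ge3$, with compact and possibly empty boundary, satisfying the dominant energy condition. Suppose that one end $M_\infty$ satisfies the decay and integrability conditions of Definition \ref{def:ads}. Suppose also that each component $\Sigma$ of $\partial M$ satisfies either $H+\tr_\Sigma K\le0$ everywhere or $H-\tr_\Sigma K\le0$ everywhere. Then the charges of $M_\infty$ satisfy \eqref{eq:main}.
\end{theorem}

\begin{proof}
As before, it suffices to show that $E+\theta\mathbf P_1\ge0$ for $|\theta|<1$.

\emph{Manifolds without boundary.} We prove slightly more: if $\partial M=\emptyset$, $\mu\ge|J|$ on $M_\infty$, and $\mu-|J|\ge-\delta$ elsewhere with $\delta>0$ small, then
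\begin{equation}\label{eq:delta}
E+\theta\mathbf P_1\ge-C\delta,
\end{equation}
where $C$ depends only on the data near $M_\infty$. There is $c_1=c_1(n)>0$ such that
\begin{equation}\label{eq:shield}
c_1\min\{\ell,\ell^2\}\,s^{n-1}\le\ell^2s^{n+1}+\tfrac14\Phi(s)\qquad(\ell\ge0,\ s>0).
\end{equation}
This is clear for $s\ge\frac12$. For $s\le\frac12$ use $c_1\ell s^{n-1}\le\ell^2s^{n+1}+c_1^2/4$.

By completeness there is a smooth function $r\ge0$ with $|dr|\le1$ which vanishes on $M_\infty$ and is proper on $\overline{M\setminus M_\infty}$. For a small $c_2=c_2(n)$, let $\ell_0$ solve
\[
\ell_0'=c_2\,\ell_0\sqrt{1+\ell_0},\qquad \ell_0(0)=\delta .
\]
It blows up at a finite time $r_1$. Take a regular value $r_2>r_1$ of $r$, and let $M'$ be the component of $\{r\le r_2\}$ containing $M_\infty$. If $M'$ has a boundary, cap it off with a second copy of $M'$ in which the end is replaced by a ball, and extend $g$ and $K$ smoothly over the cap. The new data set is asymptotically anti-de Sitter and has the same charges.

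Let $G$ be smooth, concave and nondecreasing, equal to the identity on $[0,\Lambda]$ and constant on $[2\Lambda,\infty)$. Let $\chi$ be a fixed cut-off which equals $1$ off $M_\infty$ and vanishes far out in $M_\infty$. Put $\ell=\chi\,G(\ell_0(r))$, extended by a constant over $\{r\ge r_1\}$ and the cap. Off $M_\infty$ we have $|d\ell|\le4c_2\ell\sqrt{1+\ell}$, and on $M_\infty$ we have $\ell=\delta\chi$. Choose $\Lambda$ large, depending on the cap. Then
\[
2(\mu-|J|)+c_1\min\{\ell,\ell^2\}-\frac{4|d\ell|^2}{1+2\ell^2}\ge-C\delta\,\mathbf 1_{\supp\chi}.
\]
By \eqref{eq:shield} and \eqref{eq:Phi}, the integral in Proposition \ref{prop:lower} is at least $-C\delta\int_{\supp\chi}N$. By \eqref{eq:Nend}, $\int_{\supp\chi}N$ is bounded independently of $\delta$, $\epsilon$ and the cap. Letting $\epsilon\to0$ proves \eqref{eq:delta}.

\emph{Removing the boundary.} By \eqref{eq:delta}, it is enough to replace each boundary component $\Sigma$ by a complete end on which $\mu-|J|\ge-C\delta$, for arbitrarily small $\delta$. The construction is local and symmetric under $K\mapsto-K$, so assume $H+\tr_\Sigma K\le0$. Subtract $\delta g$, times a fixed cut-off, from $K$ near $\Sigma$, and extend the data smoothly to a short collar beyond $\Sigma$. There $g=dt^2+g_t$ with $t\ge0$. For the normal $\nu=-\partial_t$ of the level sets $\Sigma_t$ we have
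\[
H+\tr_{\Sigma_t}K\le-\delta,\qquad \mu-|J|\ge-C\delta .
\]
Let $\lambda(t)=\Lambda e^{-1/t}$ and $a(t)=\int_0^t\lambda$. For $0<\kappa<1$ define
\[
g'=dt^2+e^{-2a}g_t,\qquad K'=K-(1-\kappa)\lambda e^{-2a}g_t
\]
on $[0,t_*]$, where $\lambda(t_*)=\lambda_*$. Direct computation gives
\begin{gather*}
H'=H+(n-1)\lambda,\qquad \tr_{\Sigma_t}K'=e^{2a}\tr_{\Sigma_t}K-(1-\kappa)(n-1)\lambda,\\
\mu'=\mu+(n-1)\,\partial_t\lambda+O(\lambda),\qquad J'=J+(1-\kappa)(n-1)\,\partial_t\lambda\,dt+O(\lambda),
\end{gather*}
where the error constants depend on $\lambda_*$ but not on $\Lambda$. Choose first $\lambda_*$ large, then $\kappa$ with $\kappa(n-1)\lambda_*\le\delta/2$, and finally $\Lambda$ large, so that $t_*$ and $a$ are small. Since $\partial_t\lambda=\lambda/t^2$, we get $\mu'-|J'|\ge\mu-|J|$ on $[0,t_*]$. At $t_*$ we have $H'+\tr_{\Sigma_t}K'<0<H'-\tr_{\Sigma_t}K'$. Hence
\begin{equation}\label{eq:trapped}
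|H'|<-\tr_{\Sigma_t}K'\qquad\text{on some interval }[t_1,t_*].
\end{equation}

Take $t_2\in(t_1,t_*)$ and replace $dt^2$ by $\omega(t)^2dt^2$ on $[0,t_*)$, where $\omega\ge1$, $\omega=1$ on $[0,t_2]$ and $\int\omega=\infty$. The new end is complete. The mean curvature is divided by $\omega$, so \eqref{eq:trapped} persists. Finally subtract $k(t)\,\nu\otimes\nu$ from $K'$, where $\nu$ is the new unit normal and $k\ge0$ vanishes on $[0,t_1]$. This changes $\mu'$ by $-k\tr_{\Sigma_t}K'$ and $J'$ by $-kH'\nu$. So $\mu'-|J'|$ increases by at least $k(-\tr_{\Sigma_t}K'-|H'|)$. By \eqref{eq:trapped}, a sufficiently large function $k$ restores the dominant energy condition on $[t_2,t_*)$. This gives the required end.
\end{proof}

\end{document}
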